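# Reduced words and Demazure tableaux are hard to count

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that counting the reduced words of a permutation is #P-complete, and so is evaluating a Schubert polynomial at $(1,\dots,1)$. For Demazure modules indexed by the permutations avoiding a fixed pattern, we prove a dichotomy: the dimension is computable in polynomial time if the pattern is contained in $312$ or $231$, and is #P-complete otherwise. Unless $\mathsf{VP}=\mathsf{VNP}$, neither key polynomials nor Schubert polynomials have determinantal formulas of polynomial size.

## 1. Introduction

Building on [RS] and [PS], Proctor and Willis [PW] show that the type A Demazure characters equal to flagged Schur polynomials are exactly those indexed by $312$-avoiding permutations. Flagged Schur polynomials are Jacobi–Trudi determinants [Wa], so these characters can be computed quickly. The same holds for Schubert polynomials of $2143$-avoiding and $321$-avoiding permutations, whose reduced words are also counted by determinants [St, Wa, BJS].

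Can some more general determinant do this for every permutation? We show that it cannot, under standard complexity assumptions.

Let $\partial_i$ be the divided difference operators, and put $\pi_i=\partial_i x_i$. For $w\in S_n$ and a partition $\lambda$ with at most $n$ parts, the *key polynomial* $\kappa_{w,\lambda}=\pi_w x^\lambda$ is the character of a Demazure module. Its dimension is $\chi_w(\lambda)=\kappa_{w,\lambda}(1,\dots,1)$. Write $\mathfrak S_w$ for the Schubert polynomial and $\operatorname{red}(w)$ for the number of reduced words of $w$.

Permutations are given in one-line notation and partitions in unary. Hardness refers to polynomial-time Turing reductions.

**Theorem 1.** *Computing $\operatorname{red}(w)$ is #P-complete. So is computing $\mathfrak S_w(1,\dots,1)$.*

**Theorem 2.** *Fix a permutation $\sigma$, and consider computing $\chi_w(\lambda)$ for $\sigma$-avoiding $w$. This takes polynomial time if $\sigma$ is a pattern of $312$ or of $231$. It is #P-complete for every other $\sigma$. Computing the degree of the Schubert variety $X_w$ in the embedding given by $\lambda$ is also #P-hard.*

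**Theorem 3.** *Suppose that all $\mathfrak S_w$ with $w\in S_n$ have arithmetic circuits over $\mathbb C$ of size polynomial in $n$, or that all $\kappa_{w,\lambda}$ have circuits of size polynomial in $n+|\lambda|$. Then so does the permanent, and $\mathsf{VP}=\mathsf{VNP}$.*

Theorem 3 applies in particular to determinants of polynomial size whose entries are flagged complete or elementary symmetric polynomials.

**Previous work.** Hardness of counting reduced words was conjectured by Pak and his coauthors; see [Pak, CP]. Dittmer and Pak [DP] proved hardness of counting the *elements* of a weak order interval, whereas $\operatorname{red}(w)$ counts its maximal chains. Mukhopadhyay and Qiao [MQ] proved the upper bounds #P and $\mathsf{VNP}$ for Schubert polynomials. Algorithms for $\mathfrak S_w(1,\dots,1)$ are studied in [APP].

Hardness is known for individual *coefficients*. For binary input see [Nar, ARY]. For unary Kostka and Littlewood–Richardson numbers it was announced in 2026 [Pan]; see also [SS] on hardness in Schubert calculus. Hardness of coefficients does not by itself imply hardness of evaluation, as Schur polynomials show.

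To my knowledge, Theorems 1–3 are new, apart from the polynomial-time half of Theorem 2. Two cases of Theorem 2 use the unary hardness of Kostka numbers. The appendix proves this for completeness, with no claim of priority.

**Method.** We find families in which the count, after normalization, is a polynomial in the parts of a partition. Interpolation, as in Valiant's work [V2], evaluates this polynomial at vectors that are not partitions. At such vectors distant rows can collide, and the Vandermonde product makes them interact along the edges of an arbitrary graph.

We use the #P-hardness of counting bipartite perfect matchings and of counting independent sets [V1, V2], and the $\mathsf{VNP}$-completeness of the permanent [V3].

## 2. Two tools

For a vector $y$ of length $r$, put
$$\Delta(y)=\prod_{a<b}(y_a-y_b),\qquad y!=\prod_a y_a!,\qquad \delta=(r-1,\dots,1,0).$$
The length of $\delta$ is determined by context. Unit vectors are $\mathbf e_a$, and $z^{\underline i}=z(z-1)\cdots(z-i+1)$. With the convention $1/i!=0$ for $i<0$, Vandermonde's determinant gives
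$$[x^y]\,\Delta(x)\,e^{x_1+\dots+x_r}=\det\Big[\frac1{(y_a-r+b)!}\Big]=\frac{\Delta(y)}{y!}.\tag{1}$$

Call $y\in\mathbb Z^r$ *$g$-spread* if $y_r\ge g$ and $y_a-y_{a+1}\ge g$ for all $a<r$.

**Lemma 4 (interpolation).** *Let $P$ be a polynomial of degree at most $d$ in $r$ variables, with coefficients in a $\mathbb Q$-vector space. Let $o,v,c\in\mathbb Z^r$ have entries of absolute value at most $B$. Every coefficient of $P(o+Sv+Mc)$, as a polynomial in $S,M$, is a rational linear combination of $(d+1)^3$ values of $P$ at $g$-spread vectors. These vectors, written in unary, and the combination can be computed in time polynomial in $r,d,g,B$.*

*Proof.* Put $N_0=g+2(2d+1)B$. The vector $o+Sv+Mc+N(r,\dots,1)$ is $g$-spread for integers $0\le S,M\le d$ and $N_0\le N\le N_0+d$. Interpolate on this grid and set $N=0$. ∎

For the second tool, regard the entries of $c\in\mathbb Z^r$ as *labels*. If $D$ pairs of indices have different labels, then
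$$[M^D]\,\Delta(Mc+z)=C\prod_{\substack{a<b\\c_a=c_b}}(z_a-z_b),\qquad C=\prod_{\substack{a<b\\c_a\ne c_b}}(c_a-c_b)\neq0.\tag{2}$$
Labels will always be chosen in $\{1,\dots,r\}$.

## 3. Reduced words and Schubert polynomials

Write $\mathfrak S[\alpha]$ for the Schubert polynomial of the permutation with Lehmer code $\alpha$. If $w$ has code $\alpha$, then $1^k\times w$ has code $(0^k,\alpha)$. Let $L$ be the length of $w$. We use Monk's rule and the following standard facts [Mac, BJS].

* **(S1)** If $\alpha$ is weakly decreasing, then $\mathfrak S[\alpha]=x^\alpha$. If $\alpha_i>\alpha_{i+1}$, then $\partial_i\mathfrak S[\alpha]=\mathfrak S[\dots,\alpha_{i+1},\alpha_i-1,\dots]$.
* **(S2)** For a partition $\mu$, we have $\mathfrak S[\mu_b,\dots,\mu_1]=s_\mu(x_1,\dots,x_b)$.
* **(S3)** For $\alpha\in\mathbb N^N$, we have $\mathfrak S[\alpha+(1^N)]=x_1\cdots x_N\,\mathfrak S[\alpha]$.
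* **(S4)** For $k\ge L$, the coefficient of $x_1\cdots x_L$ in $\mathfrak S_{1^k\times w}$ is $\operatorname{red}(w)$.
* **(S5)** $L!\,\mathfrak S_w(1,\dots,1)=\sum i_1\cdots i_L$, summed over the reduced words of $w$.

### 3.1. A family of permutations

Define a linear map on polynomials in $x_1,\dots,x_r$ by
$$\Theta_k(x^\gamma)=\det\big[h_{\gamma_a-a+b}(x_1,\dots,x_{k+a})\big]_{a,b=1}^r.$$

**Lemma 5.** *If the code of $w$ lies in $\mathbb N^r$, then $\mathfrak S_{1^k\times w}=\Theta_k(\mathfrak S_w)$.*

*Proof.* First, $\Theta_0$ is the identity. Subtract $x_1$ times column $b-1$ from column $b$, for $b=r,\dots,2$. This removes $x_1$ from those columns and makes the first row $(x_1^{\gamma_1},0,\dots,0)$. Now induct on $r$.

By (S1) and (S3), for $\alpha\in\mathbb N^N$,
$$\mathfrak S[0,\alpha]=\partial_1\cdots\partial_N(x_1\cdots x_N\mathfrak S[\alpha])=\pi_1\cdots\pi_N\mathfrak S[\alpha].$$
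It therefore suffices to show that $\pi_1\cdots\pi_{k+r}\Theta_k=\Theta_{k+1}$. Apply $\pi_{k+a}$ for $a=r,\dots,1$. At each step, all rows except row $a$ are symmetric in $x_{k+a},x_{k+a+1}$. In row $a$ we use $\pi_i h_d(x_1,\dots,x_i)=h_d(x_1,\dots,x_{i+1})$. The operators $\pi_k,\dots,\pi_1$ then act trivially. ∎

Divide the *rows* $1,\dots,r$ into consecutive *blocks*. Let $y$ be $(r+1)$-spread, and put $\lambda=y-\delta$. Define a permutation $w_y$ by giving its code on each block.

* On a singleton block $\{a\}$, the code is $\lambda_a$.
* On a block of size $b\ge2$, where $\lambda$ restricts to $\mu=(\mu_1,\dots,\mu_b)$, the code is
$$(\mu_{b-1}+1,\ \mu_b,\ \mu_{b-2},\ \mu_{b-3},\ \dots,\ \mu_1).$$

A *selection* $A$ consists of one row, other than the last, from each block of size at least two. Put $\mathbf e_A=\sum_{a\in A}\mathbf e_a$.

**Proposition 6.** *After setting $x_{k+a}=0$ for every row $a$ in a block of size at least two,*
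$$\mathfrak S_{1^k\times w_y}=\sum_A\Theta_k(x^{\lambda+\mathbf e_A}).\tag{3}$$

*Proof.* We first show that $\mathfrak S_{w_y}$ factors over the blocks. Within each block, repeatedly replace adjacent code entries $(p,q)$ with $p\le q$ by $(q+1,p)$. This sorts the permutation's entries in that block into decreasing order, so any two entries are exchanged at most once.

The resulting code on the block is weakly decreasing, with entries in $[\mu_b,\mu_1+b]$. Consecutive parts of $\lambda$ differ by at least $r$, so the whole code is weakly decreasing. Its Schubert polynomial is a monomial. Undo the moves using (S1). Each divided difference involves only one block. Hence $\mathfrak S_{w_y}$ is the product of the Schubert polynomials of the block codes, each in its own variables.

Next consider a block of size $b\ge2$, and number its variables $x_1,\dots,x_b$. Apply Monk's rule to $x_1\mathfrak S[\mu_b,\dots,\mu_1]$. There are two terms: the first entry of the permutation is exchanged either with the second entry or with the value $\mu_b+2$. The first term has our block code, and the second is $s_{\mu+\mathbf e_b}$. So the block's factor is $x_1s_\mu-s_{\mu+\mathbf e_b}$.

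Let $\mathcal A$ denote antisymmetrization in these $b$ variables. The bialternant formula gives
$$\mathcal A\big(x^\delta(x_1s_\mu-s_{\mu+\mathbf e_b})\big)=\Delta(x)(s_1s_\mu-s_{\mu+\mathbf e_b})=\sum_{a<b}\mathcal A(x^{\delta+\mu+\mathbf e_a}).$$
After the stated specialization, all rows of the determinant in one block use the same variables. Thus $\Theta_k(x^\gamma)$ is alternating in the entries of $\gamma+\delta$ on each block. Inside $\Theta_k$ we may therefore replace the block's factor by $\sum_{a<b}x^{\mu+\mathbf e_a}$. This proves (3). ∎

### 3.2. Proof of Theorem 1

Both functions lie in #P, since they count reduced words and reduced pipe dreams.

Let $G$ be a bipartite graph without isolated vertices, with parts $U,V$ of size $m$ and edge set $E$. Make one block for each vertex $v$. It has a row $(v,e)$ for each edge $e$ at $v$, followed by one extra row. Put the blocks of $U$ first. A selection is now a choice of one incident edge at every vertex.

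In (3), take $k\ge L$ and extract the coefficient of $x_1\cdots x_L$. By (S4) and (1),
$$\operatorname{red}(w_y)=L!\sum_A\frac{\Delta(y+\mathbf e_A)}{(y+\mathbf e_A)!}=\frac{L!}{\prod_a(y_a+1)!}\,P(y),$$
where
$$P(y)=\sum_A\Delta(y+\mathbf e_A)\prod_{a\notin A}(y_a+1).$$
The polynomial $P$ has degree at most $r^2$, and $w_y$ has size $O(r+y_1)$. An oracle for $\operatorname{red}$ therefore supplies the values needed in Lemma 4.

Give the two rows of each edge a common label, and make all labels otherwise distinct. Put $o_a=1$ in the blocks of $U$ and $o_a=0$ elsewhere. Substitute
$$y=o+S(1,\dots,1)+Mc.\tag{4}$$
The Vandermonde factor does not depend on $S$. The other factor is monic in $S$ of degree $r-2m$. By (2), the coefficient of $S^{r-2m}M^D$ in $P$ is
$$C\sum_A\ \prod_{e=uv\in E}(1+\epsilon_{u,e}-\epsilon_{v,e}).\tag{5}$$
Here $u\in U$ and $v\in V$, and $\epsilon_{v,e}$ is $1$ if $v$ selects $e$ and $0$ otherwise.

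A term is nonzero only if each edge selected by a vertex of $V$ is also selected by its other end. The $m$ edges selected by $V$ then have distinct ends in $U$. They form a perfect matching, which determines $A$, and every factor equals $1$.

So (5) is $C$ times the number of perfect matchings of $G$. This proves that $\operatorname{red}$ is #P-hard.

Finally, (S5) gives
$$L!\,\mathfrak S_{1^k\times w}(1,\dots,1)=\sum(i_1+k)\cdots(i_L+k).$$
This is a polynomial in $k$ with leading coefficient $\operatorname{red}(w)$. Its values at $k=0,\dots,L$ determine that coefficient. ∎

### 3.3. Proof of Theorem 3 for Schubert polynomials

Take $G=K_{m,m}$ in the construction above. After all the existing blocks, append a singleton block $\{a_e\}$ for each edge $e$. Give it the label of $e$ and the offset $o_{a_e}=0$. Now $r$ includes these rows.

For each spread $y$, take $k=L+r$ and specialize (3) as follows.

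* Choose $x_1,\dots,x_k\in\mathbb C$ with $e_i(x_1,\dots,x_k)=1/i!$ for $i\le k$. Then also $h_i(x_1,\dots,x_k)=1/i!$ for $i\le k$.
* Set $x_{k+a}=0$ on the old rows and $x_{k+a_e}=\eta z_e$ on the new rows.

Let $Z_e=\{z_f:a_f\le a_e\}$ and $q=m^2-m$. Multiply by $\prod_a(y_a+1)!$ and extract the coefficient of $\eta^q$. Expanding the determinants by rows and using (1), we get
$$P^*(y)=\sum_A\sum_{|\mathbf i|=q}\Delta(y+\mathbf e_A-\mathbf i)\prod_e h_{i_{a_e}}(Z_e)\prod_{a\notin A}(y_a+1)^{\underline{i_a+1}},$$
where $\mathbf i\in\mathbb N^r$ is supported on the new rows. This is a polynomial in $y$ with coefficients in $\mathbb Q[z]$.

Substitute (4) and extract the coefficient of $S^{r-2m+q}M^D$. By (2), each edge $e=uv$ contributes
$$\Delta(1+\epsilon_{u,e},\ \epsilon_{v,e},\ -i_{a_e})\;h_{i_{a_e}}(Z_e).$$
As before, a nonzero term comes from a perfect matching. Each of its $q$ unmatched edges also requires $i_{a_e}\ge1$. Hence $i_{a_e}$ is $1$ on unmatched edges and $0$ on matched edges.

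Since $\Delta(1,0,-1)=\Delta(2,1,0)=2$, the extracted coefficient is
$$C\,2^{m^2}\Big(\prod_e t_e\Big)\operatorname{per}(1/t_e),\qquad t_e=h_1(Z_e).$$
The $t_e$ are independent linear forms in the $z_e$.

Suppose Schubert polynomials have small circuits. Extracting a coefficient in $\eta$ and applying Lemma 4 cost only a polynomial factor. Inverting the $t_e$ then gives small circuits with division for the permanent. Divisions can be eliminated at a cost polynomial in the size and the degree of the output [Str]. ∎

## 4. Demazure modules

The number $\chi_w(\lambda)$ counts the semistandard tableaux whose right key is at most the key of $w$. Willis's scanning method tests this in polynomial time (see [PW, §7]), so $\chi$ lies in #P.

For $312$-avoiding $w$, put $\phi_i=\max(w(1),\dots,w(i))$. By [PS, Theorem 14.1] and [Wa],
$$\kappa_{w,\lambda}=\det[h_{\lambda_i-i+j}(x_1,\dots,x_{\phi_i})].$$
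The Dynkin diagram symmetry gives
$$\chi_w(\lambda)=\chi_{w_0ww_0}(\lambda_1-\lambda_n,\dots,\lambda_1-\lambda_1),$$
and it exchanges $312$-avoidance with $231$-avoidance. This proves the polynomial-time half of Theorem 2.

Every other $\sigma$ contains one of
$$123,\quad132,\quad213,\quad3412,\quad321.$$
Indeed, a permutation avoiding $123$ and $321$ has at most four entries. Those with four entries are $2143$, $2413$, $3142$ and $3412$, and the first three contain $132$. It therefore suffices to prove hardness for these five patterns.

We use the following standard facts; see [PS]. The function $\chi_w$ is a polynomial of degree $L=\ell(w)$. Its top homogeneous part is
$$D_w(y)=\partial_w e^{y\cdot x}\big|_{x=0}.$$
For strict $\lambda$, the degree of $X_w$ is $L!\,D_w(\lambda)$. Poincaré duality gives
$$D_{w_0u}(y)=\mathfrak S_u(\partial/\partial y)\,\Delta(y)/\Delta(\delta).\tag{6}$$
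An oracle for $\chi_w$ computes $D_w(\lambda)$ by interpolating $\chi_w(t\lambda)$ in $t$.

### 4.1. The patterns 123, 132 and 213

Divide $1,\dots,n$ into consecutive blocks $B_0,\dots,B_q$, each of size at least two. Put
$$j_i=|B_0|+\dots+|B_{i-1}|,\qquad w=w_0s_{j_1}\cdots s_{j_q}.$$
The non-inversions of $w$ are disjoint pairs, so $w$ avoids $123$, $132$ and $213$.

Let $\omega_j=\mathbf e_1+\dots+\mathbf e_j$ and $\tau_i=x_{n-j_i+1}\cdots x_n$. For strict $\lambda$,
$$\kappa_{w,\lambda}=\sum_{\epsilon\in\{0,1\}^q}\ \prod_i(-\tau_i)^{\epsilon_i}\;s_{\lambda-\sum_i\epsilon_i\omega_{j_i}}(x).\tag{7}$$
To see this, note that the $s_{j_i}$ commute, so $X_w$ is the intersection of the $q$ divisors $X_{w_0s_{j_i}}$. These are cut out by the Plücker coordinates $p_{n-j_i+1,\dots,n}$. The intersection has codimension $q$ and is reduced, as all intersections of Schubert varieties are [BK, Chapters 2–3]. So the Koszul complex resolves $\mathcal O_{X_w}$. Twist it by the line bundle of $\lambda$. All weights that occur are dominant, and the Borel–Weil–Bott and Demazure character theorems give (7).

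By Weyl's dimension formula, $\Delta(\delta)\chi_w(\lambda)=Q(\lambda+\delta;1,\dots,1)$, where
$$Q(y;t)=\sum_\epsilon\prod_i(-t_i)^{\epsilon_i}\,\Delta\Big(y-\sum_i\epsilon_i\omega_{j_i}\Big).$$

Now take any list of factors of the form
$$\rho-(\epsilon_{b+1}+\dots+\epsilon_{b'}),\qquad \rho\in\mathbb Z,\quad 0\le b<b'\le q.\tag{8}$$
For each factor, place a row with offset $\rho$ in $B_b$ and a row with offset $0$ in $B_{b'}$. Give this pair its own label. Blocks may be padded with further rows, each with its own label and offset $0$.

By (2), $[M^D]\,Q(o+Mc;t)$ is $C$ times the sum over $\epsilon$ of $\prod_i(-t_i)^{\epsilon_i}$ times the product of the listed factors.

Let $H$ be a graph on $\{1,\dots,h\}$. Take $q=4h$ and pad every block to size at least $h+1$. Put $v_i=\epsilon_{2i}$, and use three kinds of factors.

1. For $i\le2h$, use $(0-\epsilon_{2i-1}-\epsilon_{2i})(2-\epsilon_{2i-1}-\epsilon_{2i})$. This is $-1$ if $\epsilon_{2i-1}=1-v_i$ and zero otherwise. On the surviving terms, for $i<j$,
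$$\epsilon_{2i}+\dots+\epsilon_{2j-1}=j-i+v_i-v_j.$$
Thus (8) provides every factor $\rho-(v_i-v_j)$.
2. For $i\le h$, use $(v_i-v_{h+i})^2$. This is $1$ if $v_{h+i}=1-v_i$ and zero otherwise.
3. For each edge $ij$, use $(1-d)(-2-d)$ with $d=v_i-v_{h+j}=v_i+v_j-1$. This is zero if $v_i=v_j=1$ and $-2$ otherwise.

Set $t_{2i}=z_i$ for $i\le h$, and set all other $t_i=1$. Then
$$[M^D]\,Q(o+Mc;t)=C(-2)^{|E(H)|}\sum_{I\text{ independent}}\ \prod_{i\in I}z_i.\tag{9}$$
Taking $z_i=1$ and applying Lemma 4 proves hardness for these three patterns.

**Proof of Theorem 3 for key polynomials.** Let $\zeta$ be a primitive $(h+1)$-st root of unity. In (7), put
$$x_{n+1-j_{2i}-a}=1+\eta\zeta^a(z_i-1)\qquad(1\le i\le h,\ 0\le a\le h),$$
and set the other variables to $1$.

All positive power sums of the numbers $x_a-1$ vanish modulo $\eta^{h+1}$. So every Schur polynomial in (7) is congruent to its value at $(1,\dots,1)$. Also $\tau_{2i}\equiv1+\eta(z_i-1)$ for $i\le h$, and all other $\tau_i\equiv1$.

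Truncate (7) after degree $h$ in $\eta$ and set $\eta=1$. The result is $Q(\lambda+\delta;t)/\Delta(\delta)$, with $t$ as in (9). By Lemma 4, small circuits for key polynomials give small circuits for (9). If $H$ is the line graph of $K_{m,m}$, the degree-$m$ part of (9) is a nonzero multiple of the permanent. ∎

### 4.2. The pattern 3412

We compute an arbitrary Kostka number $K_{\xi\mu}$. Pad $\xi$ and $\mu$ with zeros to a common length $k$, and put $n=k+|\mu|$. Choose $u\in S_n$ with $\mathfrak S_u=s_\xi(x_1,\dots,x_k)$. Then $w=w_0u$ has at most one ascent, so it avoids $3412$. By (6),
$$\Delta(\delta)D_w(y)=\Delta(y_{k+1},\dots,y_n)\cdot s_\xi\Big(\frac{\partial}{\partial y_1},\dots,\frac{\partial}{\partial y_k}\Big)\Big[\Delta(y_1,\dots,y_k)\prod_{i\le k<a}(y_i-y_a)\Big].$$

Choose $c_{k+1},\dots,c_n$ so that each $i\le k$ occurs $\mu_i$ times. After differentiating, put $y_i=i$ for $i\le k$ and $y_a=c_a+Ma$ for $a>k$. Lemma 4 computes the resulting polynomial in $M$. Divide by the known nonzero polynomial $\Delta(y_{k+1},\dots,y_n)$ and set $M=0$.

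At $M=0$, the bracket equals $g(y)\prod_{i\le k}(y_i-i)^{\mu_i}$, where $g$ is an explicit product and $g(1,\dots,k)\ne0$. The differential operator is homogeneous of order $|\mu|$. The value obtained is therefore
$$K_{\xi\mu}\,\mu!\,g(1,\dots,k).$$
By the appendix, this proves hardness for $3412$. Only $D_w$ was used, so it also proves the statement about degrees.

### 4.3. The pattern 321

Let $\nu$ be a partition in a $J\times N$ rectangle. Define $w\in S_{J+N}$ by
$$w(J+1-a)=\nu_a+J+1-a,\qquad w(J+b)=J+b-\nu'_b.$$
It has at most one descent, so it avoids $321$. Introduce row variables $X_a=x_{J+1-a}$ and column variables $Y_b=x_{J+b}$, and put
$$\Gamma_\nu=\Delta(X)\Delta(Y)\prod_{(a,b)\in\nu}(Y_b-X_a).$$

**Lemma 7.** $D_w(y)=[X^{\nu+\delta}Y^{\nu'+\delta}]\ \Gamma_\nu\,e^{y\cdot x}$.

*Proof.* We show that for every polynomial $f$,
$$(\partial_wf)(t)=\operatorname{Res}_x\frac{f(x)\Gamma_\nu(x)}{\prod_{i\le J}\prod_{c\le w(i)}(x_i-t_c)\ \prod_{i>J}\prod_{c\ge w(i)}(x_i-t_c)},$$
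where $\operatorname{Res}$ sums all finite residues in each variable. Setting $t=0$ then gives the lemma.

For $\nu=\varnothing$, take residues in the orders $x_1,\dots,x_J$ and $x_{J+N},\dots,x_{J+1}$. At each step the Vandermonde factors cancel every pole except $x_i=t_i$. The result is $f(t)$.

Adding a box $(a,b)$ replaces $w$ by $s_cw$, where $c=w(J+1-a)$ and $c+1=w(J+b)$. The integrand is symmetric in $t_c,t_{c+1}$ except for the factor $1/((X_a-t_c)(Y_b-t_{c+1}))$. Applying $\partial_c$ in the variables $t$ turns this factor into
$$\frac{Y_b-X_a}{(X_a-t_c)(X_a-t_{c+1})(Y_b-t_c)(Y_b-t_{c+1})}.$$
This gives the formula for the larger shape. ∎

An expression $[x^d]\,\Gamma e^{y\cdot x}$ can be simplified in two ways.

* **Dropping full columns.** In Lemma 7, suppose the first column has height $J$ and its $y$-value is $0$. Its required exponent $J+N-1$ equals its degree in $\Gamma$. Extracting that coefficient removes the variable and leaves all other required exponents unchanged. This step can be repeated.
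* **Erasing.** Let $A$ be a set of row variables, or a set of column variables, whose $y$-values all equal a parameter $M$ used nowhere else. Extracting the coefficient of $M^{|d_A|-\binom{|A|}2}$ selects the part of $\Gamma$ of lowest degree in $A$. By (1), this removes $A$ and contributes the factor $\pm\Delta(d_A)/d_A!$. Each remaining exponent drops by the number of factors of $\Gamma$ joining its variable to $A$. The sign is read off from those factors.

We now compute a Littlewood–Richardson coefficient $c^\tau_{\xi\mu}$, where $|\tau|=|\xi|+|\mu|$ and all three partitions lie in a $k\times l$ rectangle. Put $j=k+l$, and write
$$s_\xi(X_1,\dots,X_k)\Delta(X_1,\dots,X_j)=\sum_\gamma b_\gamma X^\gamma,\qquad \Lambda(\beta)=\sum_\gamma b_\gamma\prod_a\beta_a^{\underline{\gamma_a}}.$$
With $\tilde\alpha_b=k-\alpha'_{l+1-b}$, the dual Cauchy identity reads
$$\prod_{a\le k,\ b\le l}(Y_b-X_a)=\sum_{\alpha\subseteq(l^k)}(-1)^{|\alpha|}s_\alpha(X_1,\dots,X_k)\,s_{\tilde\alpha}(Y).\tag{10}$$
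Apply it to the factors of $\Delta(X_1,\dots,X_j)$ that join the first $k$ variables to the last $l$. For $\gamma=(\tau+\delta,\tilde\mu+\delta)$, it gives $b_\gamma=\pm c^\tau_{\xi\mu}$. Homogeneity gives $\Lambda(\gamma)=\gamma!\,b_\gamma$. By Lemma 4, it suffices to compute $\Lambda(\beta)$ for $(l+1)$-spread $\beta$.

Let $\theta=(l^k,0^l)$, with $j$ rows and $l$ columns. Put
$$\rho_a=\beta_1+\theta_a+j-a-\beta_a,\qquad \rho^*_b=\xi'_{l+1-b},\qquad \rho_0=\rho_0^*=0.$$
Both sequences are nonnegative and weakly increasing. Build $\nu$ from $\theta$ in three steps:

1. Insert $\rho_a-\rho_{a-1}$ copies of row $a$ just before it.
2. Insert $\rho_b^*-\rho_{b-1}^*$ copies of column $b$ just before it.
3. Prepend $\beta_1$ full columns.

Give the original rows $y$-value $1$, and the original and full columns $y$-value $0$. Give the copied rows $y$-value $S$ and the copied columns $y$-value $M$. Lemma 4 computes all coefficients of $D_w(y)$ in $S,M$.

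Drop the full columns, erase the copied rows, and then erase the copied columns. At each erasure the exponents $d_A$ are distinct and nonnegative, so the factor is known and nonzero. The remaining exponents are
$$\beta_1+\theta_a+j-a-\rho_a=\beta_a\quad\text{and}\quad k+l-b-\rho_b^*=(\tilde\xi+\delta)_b.$$
We have therefore computed
$$[X^\beta Y^{\tilde\xi+\delta}]\ \Gamma_\theta\,e^{X_1+\dots+X_j}=(-1)^{|\xi|}\Lambda(\beta)/\beta!,$$
where the equality follows from (10). All shapes used have polynomial size.

Finally, $K_{\xi\alpha}=c^\tau_{\xi\mu}$ for $\tau_i=\alpha_i+\alpha_{i+1}+\cdots$ and $\mu_i=\tau_{i+1}$, since $s_{\tau/\mu}=h_\alpha$. Hardness follows from the appendix. This completes the proof of Theorem 2. ∎

## Appendix. Kostka numbers with unary input

**Proposition 8** (cf. [Pan]). *Computing $K_{\lambda\mu}$ is #P-hard for unary input.*

The proof uses a filtration of Farahat–Higman type and, as in [DP], reduction modulo small primes.

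*Proof.* We count the perfect matchings of a graph on $\{1,\dots,n\}$, with $n\ge2$ even. Put
$$\nu_i=6n^3+2ni^2+i,\qquad\mu_i=\nu_i+1,\qquad m=|\mu|.$$
For $i\ne j$, the only subset of indices with $\nu$-sum $\nu_i+\nu_j$ is $\{i,j\}$. The size of the sum forces two elements, and the sum then determines $i+j$ and $i^2+j^2$.

Define commuting operators $(T_af)(y)=y_af(y-\mathbf e_a)$. For $y=\lambda+\delta$ and $N=|\lambda|-m\ge0$, equation (1) gives
$$K_{\lambda,(\mu,1^N)}=[x^y]\,\Delta\, h_\mu h_1^N=\frac{N!\,\Delta(y)}{y!}\,F(y),\qquad F=\Delta^{-1}h_\mu(T)\Delta.$$

We express $F$ in the power sums $P_d=\sum_a y_a^d$. The operator $\mathcal D_q=\Delta^{-1}\big(\sum_aT_a^q\big)\Delta$ acts by
$$\mathcal D_qf=\sum_a y_a^{\underline q}R_a\,f(y-q\mathbf e_a),\qquad R_a=\prod_{b\ne a}\frac{y_a-q-y_b}{y_a-y_b}.$$
Partial fractions give
$$\sum_a y_a^sR_a=-\frac1q[z^{s+1}]\prod_a\frac{1-(y_a+q)z}{1-y_az}=-\frac1q[z^{s+1}]\exp\Big(-\sum_{t\ge1}\frac{z^t}t\sum_{d<t}\binom td q^{t-d}P_d\Big).$$
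Only $s\le m$ is needed. These formulas therefore express $F$ as a polynomial in $P_0,\dots,P_m$ whose coefficients are $p$-integral for every prime $p>m+1$.

Reduce modulo such a prime, set $P_0=0$, and give $P_d$ weight $d-1$. For $s\ge1$, the last display is $P_s$ plus terms of lower weight. Hence, up to terms of lower weight,
$$\mathcal D_q(P_{d_1}\cdots P_{d_k})=\sum_{I\subseteq\{1,\dots,k\}}P_{q+\sum_{i\in I}(d_i-1)}\prod_{i\in I}(-qd_i)\prod_{i\notin I}P_{d_i}.$$
In particular, $\mathcal D_q$ raises weight by at most $q-1$.

In the power sum expansion of $h_\mu$, every term other than $p_\mu/\prod_i\mu_i$ has more than $n$ factors. So $F$ has weight at most $m-n$. Its part of that weight is a linear combination, over set partitions of $\{1,\dots,n\}$, of the products $\prod_B P_{1+\sum_{i\in B}\nu_i}$. A partition into pairs has coefficient $(-1)^{n/2}$.

Set $P_d=z^{d-1}$ if $d-1=\nu_i+\nu_j$ for an edge $ij$, and $P_d=0$ otherwise. Then $F$ has degree at most $m-n$ in $z$. Its coefficient of $z^{m-n}$ is $(-1)^{n/2}$ times the number of perfect matchings.

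Any prescribed $P_1,\dots,P_m\in\mathbb F_p$, together with $P_0=0$, can be realized. Take each $a\in\mathbb F_p^*$ with multiplicity in $\{1,\dots,p\}$ congruent to $-\sum_dP_da^{-d}$. Lift these residues to a $p$-spread vector $y$ with entries at most $2p^3$.

A Kostka oracle thus evaluates $F$ at every $z\in\mathbb F_p$. Interpolation gives the number of matchings modulo $p$. The first $n^2$ primes above $m+1$ determine it by the Chinese remainder theorem. ∎

## References

* [APP] D. Anderson, G. Panova, L. Petrov, *Computation and sampling for Schubert specializations*, arXiv:2603.20104.
* [ARY] A. Adve, C. Robichaux, A. Yong, *Computational complexity, Newton polytopes, and Schubert polynomials*, arXiv:1810.10361.
* [BJS] S. Billey, W. Jockusch, R. Stanley, *Some combinatorial properties of Schubert polynomials*, J. Algebraic Combin. 2 (1993).
* [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
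* [CP] S. H. Chan, I. Pak, *Computational complexity of counting coincidences*, Theoret. Comput. Sci. (2024).
* [DP] S. Dittmer, I. Pak, *Counting linear extensions of restricted posets*, Electron. J. Combin. 27 (2020).
* [Mac] I. G. Macdonald, *Notes on Schubert Polynomials*, LaCIM, 1991.
* [MQ] P. Mukhopadhyay, Y. Qiao, *Sparse multivariate polynomial interpolation on the basis of Schubert polynomials*, Comput. Complexity 26 (2017).
* [Nar] H. Narayanan, *On the complexity of computing Kostka numbers and Littlewood–Richardson coefficients*, J. Algebraic Combin. 24 (2006).
* [Pak] I. Pak, *What is a combinatorial interpretation?*, arXiv:2209.06142.
* [Pan] G. Panova, *Counting contingency tables, Kostka numbers, and Littlewood–Richardson coefficients with unary inputs is #P-complete*, preprint, 2026, as cited in [SS].
* [PS] A. Postnikov, R. Stanley, *Chains in the Bruhat order*, J. Algebraic Combin. 29 (2009).
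* [PW] R. Proctor, M. Willis, *Parabolic Catalan numbers count flagged Schur functions and their appearances as type A Demazure characters (key polynomials)*, Discrete Math. Theor. Comput. Sci. 19:3 (2017).
* [RS] V. Reiner, M. Shimozono, *Key polynomials and a flagged Littlewood–Richardson rule*, J. Combin. Theory Ser. A 70 (1995).
* [SS] *A Schubert Sandwich: #P-Hardness and Conditional Completeness*, arXiv:2612.11453.
* [St] R. Stanley, *On the number of reduced decompositions of elements of Coxeter groups*, European J. Combin. 5 (1984).
* [Str] V. Strassen, *Vermeidung von Divisionen*, J. Reine Angew. Math. 264 (1973).
* [V1] L. Valiant, *The complexity of computing the permanent*, Theoret. Comput. Sci. 8 (1979).
* [V2] L. Valiant, *The complexity of enumeration and reliability problems*, SIAM J. Comput. 8 (1979).
* [V3] L. Valiant, *Completeness classes in algebra*, STOC 1979.
* [Wa] M. Wachs, *Flagged Schur functions, Schubert polynomials, and symmetrizing operators*, J. Combin. Theory Ser. A 40 (1985).
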